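\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks,breaklinks]{hyperref}

\title{Two thirds of the Temperley--Lieb representations are unfaithful}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\TL}{\mathrm{TL}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\cp}{\mathsf{cap}}
\newcommand{\cu}{\mathsf{cup}}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}

\begin{document}

\begin{abstract}
We show that the unfaithfulness of the Burau representation spreads to a
large part of Jones' family of braid group representations. Over
$\ZZ[v,v^{-1}]$, the representation of $B_n$ attached to a partition
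$\lambda$ is unfaithful if $\lambda_1>3n/4$, and also if $\lambda=(n-k,k)$
with $n\geq 3k+3$. Asymptotically, the latter are two thirds of the
irreducible representations of the Temperley--Lieb algebra. We also find
knots in the solid torus, of arbitrarily large wrapping number, whose
Kauffman bracket is a multiple of that of the core.
\end{abstract}

\maketitle

\section{Introduction}

To each partition $\lambda$ of $n$, Jones attached an irreducible
representation $\pi_\lambda$ of the braid group $B_n$, defined over
$\ZZ[v,v^{-1}]$ \cite{Jones}. The partitions with at most two rows make up
the Temperley--Lieb representation, from which the Jones polynomial is
computed. Whether the Temperley--Lieb representation is faithful is a
long-standing problem \cite[Problem 6.1]{Ohtsuki}. A kernel element would
lead to a non-trivial knot with trivial Jones polynomial
\cite{Bigelow02,Ito}. By a theorem of Long \cite{Long}, one exists precisely
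when every two-row $\pi_\lambda$ has a non-central kernel element. So one
would like to know which $\pi_\lambda$ are faithful.

Nearly all work on this question concerns the Burau representation
$\pi_{(n-1,1)}$. It is unfaithful for $n\geq5$, by results of Moody, Long and
Paton, and Bigelow \cite{Moody,LP93,Bigelow99}. For $n=4$ it is unfaithful
modulo $2$ and $3$ by Cooper and Long \cite{CL97,CL98}, and modulo $5$ by
Gibson, Williamson and Yacobi \cite{GWY}. Bharathram, Birman and Brendle have
recently announced that for $n=4$ it is faithful over $\ZZ[v,v^{-1}]$
\cite{BBB}.

Two further families have kernels for formal reasons. Up to scalars, the
representations attached to hooks are exterior powers of the Burau
representation, and those attached to rectangles factor through the mapping
class group of a punctured sphere \cite{Jones,Kasahara}. To our knowledge, no
other $\pi_\lambda$ has been shown to be unfaithful. Already
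$\pi_{(n-2,2)}$ might have been expected to be faithful, because it is
obtained from a specialisation of the faithful Lawrence--Krammer
representation \cite{Lawrence,Bigelow01,Krammer}. Our main result shows that
it is not, and goes much further.

\begin{Theorem}\label{thm:main}
Let $n\geq5$.
\begin{enumerate}
\item There is a non-trivial braid in $B_n$ which lies in the kernel of
$\pi_\lambda$ for every $\lambda$ with $\lambda_1>3n/4$.
\item There is a non-trivial braid in $B_n$ which lies in the kernel of
$\pi_{(n-k,k)}$ for every $k$ with $3k+3\leq n$.
\end{enumerate}
\end{Theorem}

Our second result concerns knots. The Kauffman bracket of a knot in the solid
torus is a polynomial in the class of the core. Its degree is at most the
\textbf{wrapping number}, the least number of points in which the knot meets
a meridian disc. Hoste and Przytycki conjectured that equality always holds
\cite{HP}. Ren recently disproved this, with a knot of wrapping number four
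and degree at most two \cite{Ren}. We show that the degree gives no upper
bound at all on the wrapping number.

\begin{Theorem}\label{thm:wrap}
For every $w\geq3$ there is a knot $K_w$ in the solid torus with wrapping
number $w$ whose Kauffman bracket has degree at most $2$. If $w$ is odd, the
bracket is a multiple of the class of the core, and the Jones polynomial of
the satellite with pattern $K_w$ and any companion $C$ is
$V_{K_w(C)}=V_{K_w}V_C$.
\end{Theorem}

We make a few comments on these statements.
\begin{enumerate}
\item There are $\lfloor n/2\rfloor+1$ partitions with at most two rows, and
Theorem \ref{thm:main}(2) covers $\lfloor n/3\rfloor$ of them. When
$k\equiv2\pmod 3$ the proof needs only $n\geq3k+2$. In particular
$\pi_{(n-2,2)}$ is unfaithful for all $n\geq8$.
\item The kernel elements are integral, so they remain kernel elements modulo
every prime and at every value of $v$. Their mirror images do the same job
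for the transposed partitions.
\item The proofs start from Bigelow's examples \cite{Bigelow99}. No computer
is needed, and we do not use \cite{BBB}.
\item We do not decide whether the whole Temperley--Lieb representation is
faithful, whether the Jones polynomial detects the unknot, or whether
$4$-strand Burau is faithful modulo primes $p\geq7$. The limits of the
method are discussed in \S\ref{sec:limits}.
\end{enumerate}

\section{Recollections}\label{sec:recollections}

We write $\sigma_1,\dots,\sigma_{n-1}$ for the Artin generators, $P_n$ for
the pure braid group, and $\Delta_j^2$ for the full twist on the first $j$
strands. Braids act on the left, so the rightmost letter acts first. We work
over $\Bbbk=\QQ(v^{1/2})$ and put $t=v^2$. For $e\in\ZZ$, let
$[e]_u=(1-u^e)/(1-u)$, a Laurent polynomial in $u$.

\subsection{Words and particles}
The \textbf{Hecke algebra} is the quotient of $\Bbbk B_n$ by the relations
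$(\sigma_i-1)(\sigma_i+t)=0$. It is semisimple, and the $\pi_\lambda$ are its
irreducible representations. We label them so that $\pi_{(n)}$ is trivial.

Fix $N\geq2$ and let $V$ have as basis the letters $0,1,\dots,N-1$. Then
$V^{\otimes n}$ has a basis of words of length $n$. The Hecke algebra acts on
it \cite{Jimbo}, with $\sigma_i$ changing the letters in positions $i,i+1$ by
\begin{equation}\label{eq:words}
ab\mapsto\begin{cases}
ab & \text{if } a=b,\\
v\cdot ba & \text{if } a<b,\\
v\cdot ba+(1-t)\cdot ab & \text{if } a>b.
\end{cases}
\end{equation}
We call a non-zero letter a \textbf{particle}. Braids preserve the number of
particles. Let $V^{\otimes n}_{\leq k}$ be the span of the words with at most
$k$ particles.

The words with a given content span a permutation module, and $\pi_\lambda$
occurs in it exactly when $\lambda$ dominates the content \cite{DJ}. Hence:
\begin{equation}\label{eq:young}
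\pi_\lambda \text{ occurs in } V^{\otimes n}_{\leq k}
\iff \lambda \text{ has at most $N$ rows and } n-\lambda_1\leq k.
\end{equation}

\subsection{Moving one strand}
Let $F_m$ be the kernel of the map $P_{m+1}\to P_m$ which forgets the first
strand. Put $b_p=\sigma_p\cdots\sigma_1$ and $b_0=1$. The group $F_m$ is free
on the elements
\[
a_j=b_{j-1}^{-1}\sigma_j^2b_{j-1},\qquad 1\leq j\leq m.
\]
Let $\sh^p$ be the shift $\sigma_i\mapsto\sigma_{i+p}$. For $g\in F_m$ set
\begin{equation}\label{eq:shift}
g^{(p)}=b_p^{-1}\,\sh^p(g)\,b_p .
\end{equation}
Then $a_j^{(p)}=a_{p+j}$. Thus $g^{(p)}$ is a copy of $g$ in which the first
strand travels around the block of strands $p+2,\dots,p+m+1$.

The next lemma is standard (cf.\ \cite{Long}).

\begin{Lemma}\label{lem:push}
Let $G$ be a normal subgroup of $P_{m+1}$ containing an element $\beta$ which
is not central in $B_{m+1}$. Then $G\cap F_m\cap[P_{m+1},P_{m+1}]\neq1$.
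\end{Lemma}

\begin{proof}
The commutators $[\beta,a_j]$ lie in this intersection. Suppose they are all
trivial. Each $a_j$ is the Dehn twist about a curve enclosing two punctures,
so $\beta$ preserves this curve \cite[\S3.3]{FM}. It therefore commutes with
the half twist $b_{j-1}^{-1}\sigma_jb_{j-1}$. These half twists generate
$B_{m+1}$, a contradiction.
\end{proof}

\subsection{Weighted strands}
Give each of $n$ strands an invertible \textbf{weight} $x_i$ and a coordinate
$z_i$. Weights travel with their strands. If positions $i,i+1$ carry weights
$x,y$ and coordinates $z,z'$, let
\begin{equation}\label{eq:cross}
\sigma_i:(z,z')\mapsto\big(z+x(z'-z),\,z\big),\qquad
\sigma_i^{-1}:(z,z')\mapsto\big(z',\,z'+y^{-1}(z-z')\big),
\end{equation}
leaving the other coordinates alone. In this way every braid defines a linear
map. On pure braids we get the \textbf{Gassner representation}
$\gamma_x:P_n\to\GL_n$ at $x=(x_1,\dots,x_n)$. Permuting the weights
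conjugates its kernel in $B_n$. When all weights equal $t$, we get the
unreduced Burau representation $\pi_{(n)}\oplus\pi_{(n-1,1)}$.

From \eqref{eq:cross} we find, for all $e\in\ZZ$,
\begin{align}
\sigma_i^{2e}(z,z')&=(z,z')+[e]_{xy}\,(z'-z)\,\big(x(1-y),\,x-1\big),
\label{eq:even}\\
\sigma_i^{e}(z,z')&=(z,z')+[e]_{-t}\,(z'-z)\,(t,-1)\qquad\text{if }x=y=t.
\label{eq:power}
\end{align}
The vector $\mathbf 1=(1,\dots,1)$ is fixed by all braids. Braids on the
first $j$ strands preserve
\[
\ell_j(z)=\sum_{i\leq j}x_1\cdots x_{i-1}(1-x_i)z_i ,
\]
and the full twist acts by
\begin{equation}\label{eq:twist}
\Delta_j^2:\ z_i\mapsto x_1\cdots x_j\,z_i+\ell_j(z)\qquad(i\leq j).
\end{equation}
Indeed, it suffices to check this for generic weights. Let $f_i$ be the
affine map of the line with multiplier $x_i$ and fixed point $z_i$. Then
\eqref{eq:cross} is Artin's action $(f,f')\mapsto(ff'f^{-1},f)$. This action
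preserves the product $f_1\cdots f_j:\zeta\mapsto x_1\cdots
x_j\zeta+\ell_j(z)$, and the full twist conjugates by it.

\subsection{Two letters}\label{sec:sl2}
Suppose $N=2$. Let $\UU=U_q(\mathfrak{sl}_2)$ with $q=v^{-1}$, and let $V_c$
be its simple module of highest weight $c$. Write $u_0$ for a highest weight
vector and $u_1=Fu_0$. The braiding of two modules is the flip composed with
\[
q^{H\otimes H/2}\big(1+(q-q^{-1})E\otimes F+\cdots\big),
\]
where the omitted terms are multiples of $E^r\otimes F^r$ with $r\geq2$
\cite{Kassel,JK}. After dividing by $q^{cd/2}$, the braiding $V_c\otimes
V_d\to V_d\otimes V_c$ sends $u_0\otimes u_0$ to $u_0\otimes u_0$, and
\begin{equation}\label{eq:R}
u_0\otimes u_1\mapsto v^c\,u_1\otimes u_0,\qquad
u_1\otimes u_0\mapsto v^d\,u_0\otimes u_1+(1-t^c)\,u_1\otimes u_0 .
\end{equation}
For $V=V_1$ we recover \eqref{eq:words}. So $B_n$ commutes with $\UU$ on
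$V^{\otimes n}$, and $V^{\otimes n}_{\leq k}$ is the sum of the weight spaces
of weight at least $n-2k$. We will need the following well-known
consequence (cf.\ \cite{JK}).

\begin{Lemma}\label{lem:top}
Let $X\in[P_n,P_n]$ act on $V_{c_1}\otimes\cdots\otimes V_{c_n}$ by the
braiding. It acts trivially on the highest weight space. If all $c_i\geq1$,
its action on the next weight space is conjugate to $\gamma_x(X)$, where
$x_i=t^{c_i}$.
\end{Lemma}

\begin{proof}
All linking numbers of $X$ vanish, so the scalars $q^{\pm cd/2}$ cancel. This
gives the first claim. The next weight space has a basis
$\epsilon_1,\dots,\epsilon_n$, where $\epsilon_i$ has $u_1$ in position $i$
and $u_0$ elsewhere. Write a vector as $\sum_i
v^{c_1+\cdots+c_{i-1}}z_i\epsilon_i$, using the current order of the factors.
Then \eqref{eq:R} becomes \eqref{eq:cross}.
\end{proof}

\section{Basic idea}\label{sec:idea}

By \eqref{eq:young}, a braid in the Burau kernel does nothing to a word
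unless at least two particles lie on its strands. Take two such braids which
have just one strand in common. At most one particle can sit on the shared
strand, so it takes three particles for the braids to interact. On words with
two particles they commute, although they need not commute in the braid
group.

To iterate this, call a pair $(m,k)$ \textbf{good} if some non-trivial
element of $F_m$ acts trivially on $V^{\otimes(m+1)}_{\leq k}$. This notion
depends on $N$. The pair $(1,0)$ is good, and if $(m,k)$ is good then so is
$(m+1,k)$.

Bigelow proved that the Burau representation of $B_5$ has non-trivial kernel
\cite{Bigelow99}. Its elements are pure, as one sees by setting $t=1$. They
have exponent sum zero, as one sees from the determinant, so the non-trivial
ones are not central. Lemma \ref{lem:push} and \eqref{eq:young} now show that
\begin{equation}\label{eq:bigelow}
(4,1)\text{ is good for every }N.
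\end{equation}

\begin{Proposition}\label{prop:add}
If $(m,k)$ and $(m',k')$ are good, then so is $(m+m',k+k')$.
\end{Proposition}

\begin{proof}
Let $g\in F_m$ and $h\in F_{m'}$ be elements witnessing this. Then $g$ and
$h^{(m)}$ are non-trivial elements of complementary free factors of
$F_{m+m'}$, so $[g,h^{(m)}]\neq1$. Conjugating by $b_m$ turns them into
\[
\bar g=b_m\,g\,b_m^{-1}\qquad\text{and}\qquad \bar h=\sh^m(h).
\]
The braid $\bar g$ acts on positions $1,\dots,m+1$ and fixes every word with
at most $k$ particles there. The braid $\bar h$ acts on positions
$m+1,\dots,m+m'+1$ and fixes every word with at most $k'$ particles there.

Apply $\bar h-1$ to a word with at most $k+k'$ particles. Each word in the
result has at least $k'+1$ particles in positions $\geq m+1$, and hence at
least $k'$ in positions $>m+1$. This leaves at most $k$ in positions $\leq
m+1$, so the word is killed by $\bar g-1$. Thus $(\bar g-1)(\bar h-1)=0$ on
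$V^{\otimes(m+m'+1)}_{\leq k+k'}$. By symmetry $(\bar h-1)(\bar g-1)=0$ there
too. Hence $[g,h^{(m)}]$ acts trivially on this space.
\end{proof}

This spends four strands on each particle. To spend only three, we will treat
a whole block of strands as a single weighted strand.

\section{The construction}\label{sec:construction}

In this section $N=2$. Call a quadruple $(c_1,c_2,c_3,c_4)$ of positive
integers \textbf{admissible} if the kernel of the Gassner representation of
$P_5$ at $(t,t^{c_1},t^{c_2},t^{c_3},t^{c_4})$ contains a non-central braid.
Our supply of these comes from the next proposition, whose braid is modelled
on the $6$-strand example in \cite{Bigelow99}.

\begin{Proposition}\label{prop:seed}
Suppose that $x_1x_3=x_4x_5=u$ and $x_2=u^r$ for some $r\geq1$. Then the
kernel of $\gamma_x:P_5\to\GL_5(\Bbbk)$ contains a non-central braid. In
particular $(2,1,1,1)$ is admissible, and so is $(3r,2,2,1)$ for all
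$r\geq1$.
\end{Proposition}

\begin{proof}
Put $f=r+1$ and
\[
g=\sigma_2\sigma_1^{1-2f}\sigma_2\cdot\sigma_4^{2f-1},\qquad
S=\sigma_3^2,\qquad S'=g^{-1}\sigma_3^2\,g .
\]
For the moment we leave $x_2$ arbitrary. By \eqref{eq:even},
\[
\gamma_x(S)z=z+(z_4-z_3)\,\alpha,\qquad
\alpha=\big(0,\,0,\,x_3(1-x_4),\,x_3-1,\,0\big).
\]
Similarly $\gamma_x(S')z=z+\psi(z)\alpha'$ for some vector $\alpha'$, where
$\psi(z)=(gz)_4-(gz)_3$.

Let us compute $\psi(\alpha)$. The first $\sigma_2$ sends $(0,0,\alpha_3)$ to
$(0,x_2\alpha_3,0)$. Next $\sigma_1^{-2f}$ produces the first coordinate
$[-f]_u\,x_2\alpha_3\,x_1(1-x_3)$, which $\sigma_2\sigma_1$ carries to
position $3$. On the last two strands, $\sigma_4^{2f}$ produces the fifth
coordinate $[f]_u\,\alpha_4(1-x_4)$, which $\sigma_4^{-1}$ carries to
position $4$. Since $[-f]_u=-u^{-f}[f]_u$, we get
\begin{equation}\label{eq:pairing}
\psi(\alpha)=-(1-x_3)(1-x_4)\,[f]_u\,(1-x_2u^{-r}).
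\end{equation}

If $x_2=u^r$ then $\psi(\alpha)=0$. So $\gamma_x(S)$ and $\gamma_x(S')$
preserve $\langle\alpha\rangle$ and $\langle\alpha,\alpha'\rangle$, and act
trivially on the quotient by the latter. They therefore generate a solvable
group.

On the other hand, $S$ and $S'$ are Dehn twists about curves enclosing the
punctures $\{3,4\}$ and $\{1,5\}$. If these curves were disjoint, the pair
$(S,S')$ would be conjugate to $(\sigma_1^2,\sigma_3^2)$. We would then have
$(\gamma_x(S')-1)(\gamma_x(S)-1)=0$ for all weights. By \eqref{eq:pairing}
this fails at $x=(t,t,t,t,t)$. So the curves intersect essentially, and at
least twice because they lie in a disc. Hence $S$ and $S'$ generate a free
group of rank two \cite[Theorem 3.14]{FM}. This group is not solvable and has
trivial centre, which proves the first claim.

For the second, take $x=(t,t^2,t,t,t)$ and $x=(t,t^{3r},t^2,t^2,t)$.
\end{proof}

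The following is the key step. Compared with Proposition \ref{prop:add}, it
gains one particle without using any more strands.

\begin{Proposition}\label{prop:merge}
Let $(m_i,k_i)$ be good for $i=1,\dots,4$, and put $c_i=m_i-2k_i$. If
$(c_1,c_2,c_3,c_4)$ is admissible, then
\[
(m,k)=(m_1+m_2+m_3+m_4,\ k_1+k_2+k_3+k_4+1)
\]
is good.
\end{Proposition}

\begin{proof}
Divide the strands $2,\dots,m+1$ into consecutive blocks of sizes
$m_1,\dots,m_4$, so that
\[
V^{\otimes(m+1)}=V\otimes V^{\otimes m_1}\otimes\cdots\otimes V^{\otimes m_4}.
\]
We will choose five braids, and decompose $M=V^{\otimes(m+1)}_{\leq k}$ so
that on each summand one of them acts trivially. Their iterated commutator,
as in the construction of Brunnian braids, then acts trivially on $M$.

\smallskip
\emph{Step 1: the braids.} Let $h_i\in F_{m_i}$ witness that $(m_i,k_i)$ is
good, and put
\[
g_i=h_i^{(m_1+\cdots+m_{i-1})}\in F_m,\qquad G=[[[g_1,g_2],g_3],g_4].
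\]
The $g_i$ lie in the four free factors of $F_m$ corresponding to the blocks,
so $G\neq1$.

For $X\in F_4$, let $\hat X\in F_m$ be the cable in which strand $i+1$ is
replaced by the $i$-th block. Cabling sends $a_i$ to the product of the
generators of the $i$-th free factor, so it is injective. Let
\[
\mathcal N=\ker\gamma_{(t,t^{c_1},\dots,t^{c_4})}\cap F_4\cap[P_5,P_5].
\]
By Lemma \ref{lem:push}, this is a non-trivial normal subgroup of $F_4$, so
it is not cyclic. The centraliser of $G$ in $F_m$ is cyclic. We can therefore
choose $X\in\mathcal N$ with
\[
\beta=[G,\hat X]\neq1 .
\]

\smallskip
\emph{Step 2: the decomposition.} Let $\Pi_i$ be the projection of
$V^{\otimes m_i}$ onto the sum of its $\UU$-isotypic components $V_d$ with
$d\leq c_i$. We let it act on the $i$-th block. By Schur--Weyl duality it is
a linear combination of braids on that block. It therefore preserves $M$. It
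also commutes with $\hat X$, and with $\Pi_j$ and $g_j$ for $j\neq i$,
because every braid on the block does.

We claim that
\begin{equation}\label{eq:support}
g_i-1=\Pi_i\,(g_i-1)\,\Pi_i .
\end{equation}
The conjugating braid in \eqref{eq:shift} does not involve the $i$-th block,
so it suffices to prove this for $h_i$ acting on $V\otimes V^{\otimes m_i}$.
There $h_i$ commutes with $\UU$, and fixes all vectors of weight at least
$m_i+1-2k_i=c_i+1$. So it is the identity on the isotypic components $V_e$
with $e\geq c_i+1$. In other words $h_i-1=Q(h_i-1)Q$, where $Q$ projects onto
the remaining components.

The image of $1-\Pi_i$ is a sum of modules $V\otimes V_d=V_{d+1}\oplus
V_{d-1}$. Here $d\geq c_i+2$, because $d\equiv m_i\equiv c_i\pmod2$. Hence
$Q(1-\Pi_i)=0$. Since $Q$ commutes with every $\UU$-linear map, we get
$Q=Q\Pi_i=\Pi_iQ$, and \eqref{eq:support} follows.

By \eqref{eq:support}, $g_i$ commutes with $\Pi_i$ as well. So $M$ is the
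direct sum of the simultaneous eigenspaces of $\Pi_1,\dots,\Pi_4$, and each
eigenspace is preserved by $g_1,\dots,g_4$ and $\hat X$.

\smallskip
\emph{Step 3: the summands.} On an eigenspace where some $\Pi_i$ is zero,
$g_i$ acts trivially by \eqref{eq:support}. Hence so does $\beta$.

There remains the eigenspace $M_0$ on which every $\Pi_i$ is the identity.
Decompose each block into simple $\UU$-modules. Then $M_0$ consists of the
vectors of weight at least
\[
m+1-2k=(1+c_1+c_2+c_3+c_4)-2
\]
in a direct sum of modules $V_1\otimes V_{d_1}\otimes\cdots\otimes V_{d_4}$,
with $d_i\leq c_i$ and $d_i\equiv c_i\pmod2$. By naturality of the braiding,
$\hat X$ acts on each of these modules as $X$ does in Lemma \ref{lem:top}.
(The normalising scalars cancel, since $\hat X$ has exponent sum zero.)

If some $d_i<c_i$, then at most the highest weight space lies in $M_0$. If
all $d_i=c_i$, then exactly the top two weight spaces do. In both cases $X$
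acts trivially on them, by Lemma \ref{lem:top} and the definition of
$\mathcal N$. So $\hat X$, and hence $\beta$, acts trivially on $M_0$.
\end{proof}

\section{Main results}

\subsection{Kernel elements}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For (1), take $N=n$ and $k=\lfloor(n-1)/4\rfloor$. By \eqref{eq:bigelow} and
Proposition \ref{prop:add}, the pair $(4k,k)$ is good, and hence so is
$(n-1,k)$. The condition $\lambda_1>3n/4$ says that $n-\lambda_1\leq k$. Now
apply \eqref{eq:young}.

For (2), take $N=2$. Proposition \ref{prop:merge} applies to the pairs
$(4,1),(1,0),(1,0),(1,0)$, since $(2,1,1,1)$ is admissible. So $(7,2)$ is
good. This is the case $r=1$ of the statement that $(9r-2,3r-1)$ is good.
Given this statement for $r$, apply Proposition \ref{prop:merge} to
\[
(9r-2,3r-1),\quad(4,1),\quad(4,1),\quad(1,0).
\]
The corresponding quadruple is $(3r,2,2,1)$, which is admissible. So
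$(9r+7,3r+2)$ is good, which is the statement for $r+1$.

Thus $(3k+1,k)$ is good whenever $k\equiv2\pmod3$. Adding $(4,1)$ or $(7,2)$
by Proposition \ref{prop:add}, we see that $(3k+2,k)$ is good for all other
$k\geq3$. It is also good for $k=0,1$. Hence $(n-1,k)$ is good for the
largest $k$ with $3k+3\leq n$, and \eqref{eq:young} finishes the proof.
\end{proof}

\subsection{Wrapping numbers}
Consider tangles in $D^2\times[0,1]$ with $w$ endpoints on the bottom and $w$
on the top. The Kauffman bracket $\sigma_i\mapsto A+A^{-1}e_i$ expands such a
tangle $T$ in the basis of crossingless diagrams. We write $\iota(T)$ for the
coefficient of the identity diagram.

Call $T$ \textbf{taut} if every properly embedded disc with boundary
$\partial D^2\times\{\frac12\}$, transverse to $T$, meets $T$ at least $w$
times. Any such disc is isotopic to the horizontal one. So if $T$ is not taut
it factors through fewer than $w$ points, and $\iota(T)=0$. Composing with a
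braid does not affect tautness.

\begin{Lemma}\label{lem:taut}
If $T$ is taut, its closure $L$ in the solid torus has wrapping number $w$.
\end{Lemma}

\begin{proof}
Let $D$ be the meridian disc along which the ends of $T$ are glued. Among
meridian discs $E$ in general position with $\partial E\cap\partial
D=\emptyset$, choose one minimising first $|E\cap L|$, and then the number of
circles in $E\cap D$. If there are no circles, then $|E\cap L|\geq w$ by
tautness, and we are done.

Otherwise, each circle bounds a subdisc of $D$ and a subdisc of $E$. Let
$\mu$ be the least number of points of $L$ on any of these subdiscs. If $\mu$
is attained in $D$, it is attained by an innermost subdisc $\delta\subset D$.
Replace the subdisc of $E$ bounded by $\partial\delta$ with a parallel copy
of $\delta$. This removes a circle without increasing $|E\cap L|$, a
contradiction.

So $\mu$ is attained by an innermost subdisc $\varepsilon\subset E$, and the
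subdisc $\delta\subset D$ with the same boundary contains more than $\mu$
points. Then $(D\setminus\delta)\cup\varepsilon$ can be pushed off $D$, and
it meets $L$ fewer than $w$ times. This contradicts tautness.
\end{proof}

Let $\cu_i$ and $\cp_i$ be the tangles which create and annihilate strands
$i,i+1$. Put $v=A^{-2}$. In the Burau representation \eqref{eq:cross}, let
$\alpha_i$ be the vector with entries $t,-1$ in positions $i,i+1$ and zeros
elsewhere, and let $\varphi_i(z)=z_{i+1}-z_i$. For every braid $X$ we have
\begin{equation}\label{eq:iota}
\iota(\cp_j\circ X\circ\cu_i)=(\text{a power of }A)\cdot\varphi_j(X\alpha_i).
\end{equation}
Indeed, work modulo diagrams with fewer through strands than $\cu_i$. Then
$e_j\cu_i$ equals $-(v+v^{-1})\cu_j$, $\cu_j$ or $0$, according as $|i-j|$ is
$0$, $1$ or larger. So the map $\alpha_i\mapsto v^i\cu_i$ intertwines
$\sigma_j=1+\alpha_j\varphi_j$ with $1+ve_j$. Applying $\sigma_j-1$ to
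$X\alpha_i$ gives \eqref{eq:iota}.

We now take the braid underlying Bigelow's $5$-strand example
\cite{Bigelow99}, rewritten as
\[
g=\sigma_4^{-1}\sigma_3\cdot\Delta_3^2\sigma_2\sigma_1^{-5}\sigma_2\cdot
\sigma_4^5\cdot\sigma_3^{-1}\sigma_4^{-3}\cdot
\sigma_2^{-1}\sigma_1^{-2}\sigma_2^{-1}\sigma_3\sigma_1,
\]
and set
\[
X=g^{-1}\Delta_4^2\,g,\qquad T_3=\cp_2\circ X\circ\cu_4 .
\]
Since $X$ is pure, $T_3$ consists of a through strand $J$ in the first
position, an arc with both ends on the bottom, and an arc with both ends on
the top.

\begin{Proposition}\label{prop:T3}
We have $\iota(T_3)=0$ and $\iota(T_3\setminus J)\neq0$.
\end{Proposition}

\begin{proof}
Give the strands the weights $(s,t,t,t,t)$. By \eqref{eq:cross}, a strand of
weight $1$ has no effect on the coordinates of the other strands. So by
\eqref{eq:iota} we must show that $\varphi_2(X\alpha_4)$ vanishes at $s=t$
but not at $s=1$.

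We first compute the last coordinate of $z=g\alpha_4$. Put
\[
\Phi=1-t+t^2-t^3+t^4,\qquad \Psi=1-t^{-1}+t^{-2}-t^{-3}.
\]
The two rightmost factors of $g$ act in turn by
\begin{align*}
(0,0,0,t,-1)&\mapsto\big(t^2-t,\ t^2-t,\ t^2-t+s^{-1},\ 0,\ -1\big)\\
&\mapsto\big(t^2-t,\ t^2-t,\ t^2-t-t^{-2}\Phi,\ (st)^{-1}+(t-1)\Psi,\
-\Psi\big),
\end{align*}
and the weights are now $(t,s,t,t,t)$. By \eqref{eq:power}, the factor
$\sigma_4^5$ changes the fifth coordinate to
\[
y_5=-\Psi+\Phi\big((st)^{-1}+t\Psi\big).
\]
The braid $\sigma_2\sigma_1^{-5}\sigma_2$ sends $(0,0,1)$ to a vector with
third coordinate $st[-6]_{-t}$ and with $\ell_3=st(1-t)$. So by
\eqref{eq:twist}, the next factor of $g$ changes the third coordinate to
\[
y_3=t^2-t-t^{-2}\Phi\big(st(1-t)+s^2t^3[-6]_{-t}\big).
\]
Finally $\sigma_4^{-1}\sigma_3$ gives $tz_5=y_3+(t-1)y_5$. Using
$t-\Psi=t^{-3}\Phi$ and $[-6]_{-t}=t^{-6}(t-1)(1+t^2+t^4)$, this becomes
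\begin{equation}\label{eq:z5}
tz_5=(t-1)\,\Phi\,\Big(1-\frac st\Big)
\Big((t+t^{-1}+t^{-3})\Big(1+\frac st\Big)-1+\frac1{st}\Big).
\end{equation}

Put $W=st^3$. Since $\ell_5(z)=\ell_5(\alpha_4)=0$, we have
$\ell_4(z)=-W(1-t)z_5$. Then \eqref{eq:twist} gives
\[
\Delta_4^2z=Wz-W(1-t)z_5\mathbf 1+(1-Wt)z_5\,\eta,\qquad\eta=(0,0,0,0,1).
\]
As $\varphi_2$ kills $\alpha_4$ and $\mathbf 1$, we obtain
\[
\varphi_2(X\alpha_4)=(1-st^4)\,z_5\,\varphi_2(g^{-1}\eta).
\]
By \eqref{eq:z5}, $z_5$ vanishes at $s=t$ but not at $s=1$. At $s=t=1$ the
braid $g$ permutes the coordinates, taking position $2$ to position $5$, so
$\varphi_2(g^{-1}\eta)=-1$ there. Thus the last factor does not vanish at
$s=1$ either.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wrap}]
For odd $w\geq3$ we construct a taut tangle $T_w$, with one through strand
and no closed components, whose bracket involves only diagrams with one
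through strand.

The tangle $T_3$ has these properties. Its bracket is of the required form
because $\iota(T_3)=0$. By Proposition \ref{prop:T3} the tangle $T_3\setminus
J$ is taut. So every disc meets it at least twice, and meets $J$ at least
once.

Given $T_w$, let $T_{w+2}$ be obtained from $T_3$ by replacing $J$ with $w$
parallel strands, and inserting $T_w$ at the top of them. It is the union of
a copy of $T_w$ and a copy of $T_3\setminus J$. Both are taut, so $T_{w+2}$
is taut. Now expand $T_w$. Each resulting diagram is a sequence of caps,
reducing $w$ strands to one, followed by a sequence of cups. Slide the caps
down the cable to the bottom. What remains between the caps and the cups is
$T_3$, whose bracket involves only diagrams with one through strand. This
completes the induction.

For even $w$, let $T_w$ be $T_{w-1}$ together with a vertical strand. It is
taut, and its bracket involves only diagrams with at most two through
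strands.

In either case, compose $T_w$ with a braid whose permutation joins all the
components into one cycle: follow the through strands, and then the bottom
and top arcs alternately. Let $K_w$ be the closure. It is a knot, and has
wrapping number $w$ by Lemma \ref{lem:taut}. Composition cannot increase the
number of through strands. The closure of a crossingless diagram with $d$
through strands has at most $d$ essential circles, and their number has the
parity of $d$. So the bracket of $K_w$ has degree at most $2$, and for odd
$w$ it is $p(A)$ times the core, for some Laurent polynomial $p$.

Finally let $w$ be odd, and take a diagram of $C$ with writhe zero. The
satellite diagram has bracket $p(A)\langle C\rangle$, and has the same writhe
as $K_w$. Comparing with the case where $C$ is the unknot gives
$V_{K_w(C)}=V_{K_w}V_C$.
\end{proof}

\section{How far does the method go?}\label{sec:limits}

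\subsection{The remaining third}
The pairs $(1,0)$ and $(4,1)$ satisfy $m\geq3k+1$, and Propositions
\ref{prop:add} and \ref{prop:merge} both preserve this inequality. So these
two operations cannot reach $\pi_{(n-k,k)}$ with $n<3k+2$, however many
admissible quadruples one finds. Theorem \ref{thm:main}(2) is within one
strand of that limit. The representations left over include the largest
ones: those we reach account for an exponentially small fraction of
$\dim\TL_n$.

\subsection{More rows}
With more than two letters the particles can be told apart. A cabled braid
then braids the particles in different blocks with one another, even when
each block holds as few as possible. Step 3 of Proposition \ref{prop:merge}
breaks down for this reason. We do not know whether $3/4$ can be replaced by
$2/3$ in Theorem \ref{thm:main}(1).

\subsection{Future directions}

\subsubsection{Four weighted strands}
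The ratio $3$ arises because each new particle requires merging four blocks.
The proof of Proposition \ref{prop:merge} works equally well with three
blocks, given a non-central kernel element of the Gassner representation of
$P_4$ at $(t,t^{c_1},t^{c_2},t^{c_3})$. The case $c_1=c_2=c_3=1$ is
$4$-strand Burau. The other cases seem to be natural targets for the
reservoir sampling of \cite{GWY}.

\subsubsection{The unknot}
Suppose that a knot in the solid torus has wrapping number at least $3$, and
that its bracket is a multiple of the core. Twisting along the meridian does
not change its Jones polynomial, but it does change the knot type for all but
finitely many twists \cite{KMS}. An example which is unknotted in $S^3$ would
therefore give non-trivial knots with trivial Jones polynomial. We have no
reason to think that any $K_w$ is unknotted. Theorem \ref{thm:wrap} does show
that the first two conditions are compatible.

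\end{document}
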